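\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cp}{\mathcal{P}}
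\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\gl}{\mathfrak{gl}}

\begin{document}
\title[Quiver varieties and the isospectral commuting variety]{Quiver varieties and the isospectral commuting variety}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nakajima quiver varieties, isospectral commuting variety}
\subjclass[2020]{14M05, 14L30, 16G20, 17B08}

\begin{abstract}
We prove Haiman's conjecture that the isospectral commuting variety of $\gl_n$ is Gorenstein. For a complex reductive Lie algebra, we show that this variety is normal, Cohen--Macaulay or Gorenstein exactly when all simple factors are of type $A$. The proof rests on a generation theorem for the Hodge cohomology of quiver varieties of Dynkin type, which we state in terms of Nakajima categories.
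\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group with Lie algebra $\fg$ and Cartan subalgebra $\ft$. The \emph{isospectral commuting variety} is the reduced closed subvariety
\[
\fX_\fg=\overline{\{(g\cdot s,\,g\cdot t,\,s,\,t)\ :\ g\in G,\ s,t\in\ft\}}\ \subset\ \fg\times\fg\times\ft\times\ft .
\]
A point of $\fX_{\gl_n}$ is a pair of commuting matrices together with an ordering of their joint spectrum. Haiman introduced this variety in \cite[Section 8]{Haiman99} and conjectured that it is Gorenstein. The conjecture is a common strengthening of the $n!$ conjecture and of the conjecture that the variety of commuting pairs of matrices is Cohen--Macaulay. In \cite{Haiman01} he proved it over the open set of pairs which admit a cyclic vector. This case is the $n!$ theorem.

In 2012, Ginzburg \cite{Ginzburg12} used Hodge modules to show that the \emph{normalization} of $\fX_\fg$ is Gorenstein for every $\fg$, as predicted in \cite[Section 7.2]{Haiman03}. Gordon \cite{Gordon12} deduced Macdonald positivity from this result. The original conjecture was thereby reduced to the normality of $\fX_{\gl_n}$, which to our knowledge has remained open. In this paper we prove the conjecture, and we determine all Lie algebras for which its analogue holds.

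\begin{theorem}[Theorem \ref{main}]\label{intro1}
The following are equivalent: $\fX_\fg$ is normal; $\fX_\fg$ is Cohen--Macaulay; $\fX_\fg$ is Gorenstein; all simple factors of $\fg$ are of type $A$. In particular $\fX_{\gl_n}$ is normal and Gorenstein for all $n$.
\end{theorem}

Scherotzke and Sibilla \cite{SS} compare two constructions of the quantum group. They regard a quiver variety as a space of modules over a Nakajima category \cite{KS,Scherotzke}, and restrict from this space to an open subset in a way that is compatible with the convolution diagram of the Hall algebra. We also use Nakajima categories, and our argument has a similar restriction step, with differential forms in place of constructible sheaves.

Let $Q$ be a Dynkin quiver and let $\cm(v,w)$ be one of its smooth quiver varieties. The morphisms of the singular Nakajima category define functions on $\cm(v,w)$. Thus the cohomology groups of coherent sheaves on $\cm(v,w)$ are modules over a ring $A_w$, which is graded by the length of paths.

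\begin{theorem}[Theorem \ref{generation}]\label{intro2}
The graded $A_w$-module $\bigoplus_p H^p(\cm(v,w),\Omega^p)$ is generated by its elements of length zero.
\end{theorem}

The case $p=0$ is a normality statement in the tradition of Kraft and Procesi \cite{KP}. The whole theorem can be seen as a coherent counterpart of the Kirwan surjectivity theorem of McGerty and Nevins \cite{MN}. We show in Proposition \ref{bridge} that $\fX_\fg$ is normal if and only if the cotangent bundle of the flag variety has this generation property for all $p$. In type $A$ that cotangent bundle is a quiver variety.

Theorem \ref{intro1} has the following consequence in classical invariant theory. It is a two-variable version, for $\gl_n$, of the restriction theorem of Khoroshkin, Nazarov and Vinberg \cite{KNV}.

\begin{theorem}[Corollary \ref{covariants}]\label{intro3}
Let $U$ be a finite-dimensional rational $\GL_n$-module with zero weight space $U_0$. The restrictions to $\ft\times\ft$ of the equivariant polynomial maps $\gl_n\times\gl_n\to U$ generate the $\C[\ft\times\ft]$-module
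\[
\{F\in\C[\ft\times\ft]\otimes U_0\ :\ e_{ij}^kF\in(s_i-s_j,\,t_i-t_j)^k\otimes U\ \text{ for all } i\ne j,\ k\geq1\},
\]
where the $e_{ij}\in\gl_n$ are the elementary matrices.
\end{theorem}

We also extend Haiman's theorem on the isospectral Hilbert scheme to Quot schemes of every rank (Corollary \ref{quot}). Neither the $n!$ theorem nor the polygraph theorem is used.

To prove Theorem \ref{intro2} we replace the mesh relations by a potential, at the cost of an extra endomorphism $\phi$. We then stratify the resulting space twice: by the Jordan type of $\phi$, and by the submodule which the frozen vertices generate. Several ingredients come from earlier work. The first stratification appears in point counts and in Donaldson--Thomas theory, see Hausel \cite{Hausel} and Davison \cite{Davison}. We treat the second as in Kirwan \cite{Kirwan} and Teleman \cite{Teleman}. Our complex is the Cartan model for the Hochschild homology of matrix factorizations studied by Halpern-Leistner and Pomerleano \cite{HLP}. The nilpotent support condition and the regrading are modelled on Arinkin and Gaitsgory \cite{AG}. The central step is the calculation in Section \ref{jordan}: each Jordan stratum contributes only in non-positive degrees, and its contribution in degree zero is controlled by the invariant theory of general linear groups.

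\section{Quiver varieties and Nakajima categories}

\subsection{Notation}
We work over $\C$. If $t\in\C^*$ acts on a vector space as $t^r$, we say that the linear functions on that space have weight $r$. Throughout, $Q$ is a Dynkin quiver with vertex set $Q_0$ and arrow set $Q_1$. Its double $\overline Q$ has an additional reversed arrow $\bar\alpha$ for each $\alpha\in Q_1$.

\subsection{Nakajima categories}
We need the categories of \cite[Section 2]{SS} for the functor $F=\tau$ and the configuration of all objects. They have the following description. Add to $\overline Q$ a frozen vertex $\sigma(i)$ for every $i\in Q_0$, with arrows $u_i:\sigma(i)\to i$ and $\bar u_i:i\to\sigma(i)$. The \emph{regular Nakajima category} $\cR$ is the path category of this quiver modulo the mesh relations, which are the components of
\[
\sum_{\alpha\in Q_1}(\alpha\bar\alpha-\bar\alpha\alpha)+\sum_{i\in Q_0}u_i\bar u_i .
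\]
The \emph{singular Nakajima category} $\cS$ is the full subcategory on the frozen vertices. The quotient $\cp=\cR/\langle\cS\rangle$ is the preprojective algebra of $Q$. All three are graded by path length. We do not require them to be $\Hom$-finite, and our modules are covariant.

\begin{lemma}[\cite{MOV}]\label{cycles}
The space $\cp/[\cp,\cp]$ vanishes in positive length.
\end{lemma}

Section \ref{isospectral} uses only type $A$, where the lemma is elementary. Number the vertices along the diagram. The relation at $i$ identifies the two cycles of length two at $i$ up to sign. Call this element $c_i$; at an end vertex it is zero. Every closed path at $i$ is zero or a power of $c_i$ up to sign, and $c_i^r\equiv\pm c_{i-1}^r$ modulo commutators for $r\geq1$.

\subsection{Nakajima quiver varieties}
Fix $Q_0$-graded vector spaces $V$ and $W$ with dimension vectors $v$ and $w$. Let $E=E(v,w)$ be the space of representations $e=(x,u,\bar u)$ of the above quiver, with no relations imposed. Here $x$ is a representation of $\overline Q$ on $V$, and $u:W\to V$ and $\bar u:V\to W$ are graded maps. Put $G_v=\prod_i\GL(V_i)$, and identify its Lie algebra $\fg_v$ with its dual by the trace form. The mesh relations define
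\[
\mu:E\to\fg_v,\qquad \mu(e)=\sum_{\alpha\in Q_1}[x_\alpha,x_{\bar\alpha}]+u\bar u ,
\]
which is the moment map for the standard symplectic form on $E$. Thus $\mu^{-1}(0)$ is the space of $\cR$-modules of dimension $(v,w)$.

A module is \emph{costable} if it is generated by $W$. The group $G_v$ acts freely on the costable modules, and the quotient is the smooth quiver variety $\cm(v,w)$ of \cite{Nakajima94}. (Transposition exchanges this convention with the one using stable modules.) Restriction to $\cS$ maps $\cm(v,w)$ to $\rep(w,\cS)$.

Let $A_w$ be the polynomial ring with one variable for each matrix entry of each path $\bar u\,x_p\,u:W\to W$, where $p$ is a path in $\overline Q$. It is graded by path length. It maps onto the coordinate ring of $\rep(w,\cS)$, and it maps to $\C[E]^{G_v}$. Scaling $E$ gives an action of $\C^*$ on $\cm(v,w)$, whose weights we also call \emph{lengths}. In this way $H^q(\cm(v,w),\Omega^p)$ is a graded $A_w$-module.

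\begin{example}\label{flag}
Take $Q=A_{n-1}$, $v=(n-1,\dots,1)$ and $w=(n,0,\dots,0)$. By \cite[Section 7]{Nakajima94}, $\cm(v,w)$ is the cotangent bundle $T^*\cb$ of the variety of complete flags in $\C^n$, and $\bar uu$ is the Springer map. Up to an element of $G_v$, scaling all arrows by $t$ is the same as scaling the arrows directed towards $W$ by $t^2$. So length is twice the weight for the dilation of the cotangent fibres. By \cite{Kostant}, every function on $T^*\cb$ is pulled back from $\gl_n$. Hence $A_w$ and $\C[\gl_n]$ have the same image in $H^0(T^*\cb,\co)$.
\end{example}

\subsection{The potential}
Set
\[
X=X(v,w)=E\times\fg_v,\qquad f(e,\phi)=\tr(\phi\,\mu(e)).
\]
We call $(e,\phi)$ costable if the image of $u$ generates $V$ under $x$ and $\phi$. These points form an open subset $X^{\cs}$. As for any framed quiver, $X^{\cs}$ is a principal $G_v$-bundle over a smooth quasi-projective variety.

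Two copies of $\C^*$ act on $X$: the torus $T_1$ by $(e,\phi)\mapsto(e,t^2\phi)$, and the torus $T_2$ by $(e,\phi)\mapsto(te,t^{-2}\phi)$. We call the $T_1$-weight \emph{charge} and the $T_2$-weight \emph{length}. The function $f$ has charge two and length zero.

\section{Twisted Hodge cohomology of Nakajima categories}

Let $Y$ be a smooth variety with an action of $G\times T_1\times T_2$, where $G$ is any linear algebraic group, with Lie algebra $\fg$. Let $f$ be a $G$-invariant function of charge two and length zero. Consider the complex of equivariant vector bundles
\[
\cc^m(Y,G)=\bigoplus_{p+2s=m}\Omega^p_Y\otimes\Sym^s\fg^*,\qquad D=\iota+df\wedge .
\]
Its sections are forms depending polynomially on $z\in\fg$, and $\iota$ is contraction with the vector field of $z$. The map $D$ is $\co_Y$-linear, and $D^2=0$ because $f$ is invariant.

For an invariant locally closed subset $S\subset Y$, we take the hypercohomology of this complex on the stack $[Y/G]$ with support in $S$. The differential preserves length. It also preserves the integer $\nu=2(p+s)-r$, where $r$ is the charge. So the $m$-th hypercohomology group is graded by length and by $\nu$.

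\begin{definition}
We denote by $\HH^n_S(Y)$ the direct sum of the components with $m-\nu=n$, and call $n$ the \emph{degree}.
\end{definition}

Concretely, a $q$-cochain of charge $r$ with values in $\Omega^p\otimes\Sym^s\fg^*$ has degree
\begin{equation}\label{degree}
n=q-p+r .
\end{equation}
We use three standard properties.

\begin{itemize}
\item[(H1)] If $S'$ is closed in $S$, there is a long exact sequence
\[
\cdots\to\HH^n_{S'}(Y)\to\HH^n_S(Y)\to\HH^n_{S\setminus S'}(Y)\to\HH^{n+1}_{S'}(Y)\to\cdots .
\]
Its maps preserve length and are linear over invariant functions of charge zero.
\item[(H2)] The K\"unneth formula holds for a product of two such varieties, with the product of the groups and of the supports, and the sum of the functions.
\item[(H3)] Let $S$ be smooth of codimension $c$ with normal bundle $N$. The order of poles defines an exhaustive increasing filtration on the local cohomology of $\cc^\bullet(Y,G)$ along $S$, with quotients
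\[
\Sym^aN\otimes\det N\otimes\cc^\bullet(Y,G)|_S\,[-c],\qquad a\ge0 .
\]
Hypercohomology commutes with the union of this filtration, as the complexes are uniformly bounded below.
\end{itemize}

\begin{lemma}\label{change}
1) If $Y\to Y'$ is a principal $G$-bundle, then the pullback of $(\Omega^\bullet_{Y'},df\wedge)$ is quasi-isomorphic to $\cc^\bullet(Y,G)$.

2) If $Y=G\times_PY'$ for a closed subgroup $P$, then the restriction map $\cc^\bullet(Y,G)|_{Y'}\to\cc^\bullet(Y',P)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
1) Filter by $p+s$, so that only $\iota$ remains. We obtain the Koszul complexes of the surjection $\Omega^1_Y\to\fg^*\otimes\co_Y$. They resolve the exterior powers of its kernel, which is the pullback of $\Omega^1_{Y'}$.

2) The kernel $J$ of the restriction is the ideal generated by two copies of $(\fg/\fp)^*$: the conormal bundle of $Y'$, and the subspace of $\fg^*$. The map $\iota$ sends the first isomorphically onto the second. Hence, for $l\geq1$, the complex $J^l/J^{l+1}$ is the tensor product of $\cc^\bullet(Y',P)$ with an exact Koszul complex. The filtration is finite on each $\cc^m$, so $J$ is exact.
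\end{proof}

We return to $X=X(v,w)$ with the group $G_v$. The subscript $\nil$ stands for support in the closed set where $\phi$ is nilpotent.

\begin{proposition}\label{reduction}
There is an isomorphism of graded $A_w$-modules
\[
\HH^n_{\nil}(X^{\cs})\cong\bigoplus_pH^{n+p}(\cm(v,w),\Omega^p).
\]
\end{proposition}

\begin{proof}
A point $(e,\phi)$ is critical for $f$ if and only if $\mu(e)=0$ and $\phi\cdot e=0$. The second equation implies that $\ker\phi$ is stable under $x$ and contains the image of $u$. On $X^{\cs}$ this forces $\phi=0$. The same argument shows that $\mu$ is a submersion at every costable module. Hence $f$ descends to a Morse--Bott function on $Y=X^{\cs}/G_v$. Its critical locus is $\cm=\cm(v,w)$, which has codimension $2c$ for $c=\dim G_v$.

The conormal bundle of $\cm$ is spanned by the differentials of the entries of $\mu$ and $\phi$. Its determinant is therefore trivial, with a generator of charge $2c$ and length zero. By the Koszul resolution, the cohomology sheaves of $(\Omega_Y^\bullet,df\wedge)$ are the sheaves $\Omega^p_\cm$, multiplied by this generator and placed in position $2c+p$. They are supported on $\phi=0$, so the support condition has no effect.

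The torus $T_1$ acts trivially on $\cm$, so the $p$-th sheaf has $\nu=2c+2p$. These values are distinct, and the hypercohomology splits accordingly. By \eqref{degree}, the group $H^q(\cm,\Omega^p)$ has degree $q-(2c+p)+2c=q-p$. We conclude by Lemma \ref{change}.
\end{proof}

\section{Hodge cohomology of quiver varieties}

Call an invariant locally closed subset $S\subset X$ \emph{good} if $\HH^n_S(X)=0$ for $n>0$ and the $A_w$-module $\HH^0_S(X)$ is generated in length zero. Generation in length zero passes to quotients and to extensions. So by (H1), if a closed subset of $S$ and its complement in $S$ are good, then $S$ is good.

\subsection{Strata of fixed Jordan type}\label{jordan}
Fix a nilpotent $\phi\in\fg_v$ and put $S=E\times(G_v\cdot\phi)$. Write
\[
V=\bigoplus_{k\ge1}M_k\otimes J_k,\qquad J_k=\C[\phi]/(\phi^k),
\]
with $Q_0$-graded multiplicity spaces $M_k$. Let $\gamma:\C^*\to G_v$ act on $\phi^r\in J_k$ by $t^{2r+1-k}$. This is the cocharacter of an $\mathfrak{sl}_2$-triple containing $\phi$. For a representation $U$ of $\gamma$, let $U_j$ be the subspace on which $\gamma(t)$ acts as $t^j$. Put
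\[
R=\{e\in E:\phi\cdot e=0\},\qquad \fh=\{z\in\fg_v:[z,\phi]=0\},\qquad N=\fg_v/[\fg_v,\phi].
\]
The representation theory of $\mathfrak{sl}_2$ gives
\begin{equation}\label{signs}
R=\bigoplus_{j\ge0}R_j,\qquad\fh=\bigoplus_{j\ge0}\fh_j,\qquad N=\bigoplus_{j\le0}N_j .
\end{equation}
The centralizer $H$ of $\phi$ is connected. It has the Levi factor $L=\prod_{k,i}\GL(M_{k,i})$ with Lie algebra $\fh_0$, and its unipotent radical has Lie algebra $\fh_+=\bigoplus_{j>0}\fh_j$. We have $N^*=\fh$, and $\mu(R)\subset\fh$ by equivariance. Since $\mu$ is a moment map, $R$ is the radical of the quadratic form $f_\phi=f(-,\phi)$ on $E$.

The stabilizer of $\phi$ in $G_v\times T_1\times T_2$ is $H\rtimes(T_1\times T_2)$, where $T_1$ is twisted by $\gamma^{-1}$ and $T_2$ by $\gamma$. On the fibre $E\times\{\phi\}$ we compute charge and length with these twisted actions. Then linear functions on $E_j$, and on the Lie algebra component $(\fg_v)_j$, have charge $-j$. Normal vectors in $N_j$ have charge $j-2$.

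Consider the supercommutative algebra
\[
B=\Lambda\fh_+^*\otimes\Lambda N\otimes\Sym\fh^*\otimes\Omega^\bullet(R).
\]
We equip it with the sum $\delta$ of three derivations: the Chevalley--Eilenberg differential of $\fh_+$, the contraction $\iota$ for the action of $\fh$ on $R$, and the contraction of $\Lambda N$ with $\mu|_R$. We grade $B$ as follows.
\[
\begin{array}{l|c|c}
\text{generators}&\text{range}&\text{degree}\\ \hline
\text{linear functions on }R_j& j\geq0&-j\\
\text{their differentials}&j\geq0&-j-1\\
\fh_j^*\subset\Sym\fh^*&j\geq0&-j\\
\fh_j^*\subset\Lambda\fh_+^*&j\geq1&1-j\\
N_j\subset\Lambda N&j\leq0&j-1
\end{array}
\]
Thus $B$ lies in degrees $\le0$. The next proof shows in particular that $\delta^2=0$.

\begin{lemma}\label{stratum}
If the $A_w$-module $H^0(B)^L$ is generated in length zero, then $S$ is good.
\end{lemma}

\begin{proof}
We apply (H3), with $c=\dim N$. Equivariant sheaves on $S=G_v\times_HE$ are $H$-equivariant sheaves on $E$, and the cohomology of $H$ is the $L$-invariant part of the cohomology of $\fh_+$. So the $a$-th quotient of the pole filtration is computed by $K_a^L$, where
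\[
K_a=\Lambda\fh_+^*\otimes\Sym^aN\otimes\det N\otimes\Lambda\fg_v^*\otimes\Sym\fg_v^*\otimes\Omega^\bullet(E)\,[-c].
\]
Here $\Lambda\fg_v^*$ consists of the forms in $d\phi$. The differential is $D_0+D_1$, with
\[
D_0=\iota_\phi+df_\phi\wedge,\qquad D_1=d_{\mathrm{CE}}+\iota_E+\tr(d\phi\;\mu)\wedge .
\]
The operators $\iota_\phi$ and $\iota_E$ are the parts of $\iota$ acting on $\Lambda\fg_v^*$ and on $\Omega^\bullet(E)$. Count the total number of factors from $\fh_+^*$ and from the two copies of $\fg_v^*$. This number is preserved by $D_0$ and raised by one by $D_1$. Thus $K_a$ is a double complex, with finitely many terms in each cohomological degree $m$.

We compute the cohomology of $D_0$. The operator $\iota_\phi$ is the Koszul differential of the linear map $z\mapsto[z,\phi]$, so its cohomology is $\Lambda N^*\otimes\Sym\fh^*$. Let $y_1,\dots,y_\rho$ be a basis of $(E/R)^*$. Since $f_\phi$ is nondegenerate on $E/R$, the cohomology of $df_\phi\wedge$ is $dy\wedge\Omega^\bullet(R)$, where $dy=dy_1\wedge\dots\wedge dy_\rho$. Nondegeneracy also shows that $dy$ has charge $\rho$ and length zero, and that the connected group $H$ fixes it. In particular $dy$ has degree zero.

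Using $\det N\otimes\Lambda^{c-b}N^*=\Lambda^bN$, we obtain an $H$-equivariant identification
\[
H(K_a,D_0)=B\otimes\Sym^aN .
\]
For the factor $\Lambda^bN$ we have $q-p=c-(c-b)=b$. So the degrees \eqref{degree} are those of the table, and $\Sym^aN$ lies in degrees $\le-2a$ by \eqref{signs}. Hence $K_a^L$ has no cohomology in degrees $>-2a$. It follows that $\HH^n_S(X)=0$ for $n>0$, and that $\HH^0_S(X)$ is a quotient of the degree zero cohomology of $K_0^L$.

We claim that $D_1$ induces $\delta$ on $H(K_0,D_0)=B$. For $d_{\mathrm{CE}}$ this follows from $H$-equivariance. For the other two terms, choose linear complements to $R\subset E$, to $\fh\subset\fg_v$ and to $N^*\subset\fg_v^*$. They provide cocycles $dy\wedge\beta$ representing the elements $\beta\in B$. They also provide a projection $\Pi:K_0\to B$: take the coefficient of $dy$, restrict to $y=0$ and $z\in\fh$, and project $\Lambda\fg_v^*$ to $\Lambda N^*$. The map $\Pi$ kills the image of $D_0$, because that image lies in the ideal generated by the $y_l$ and by $\fh^\perp\subset\Sym\fg_v^*$. So the induced differential is $\beta\mapsto\Pi D_1(dy\wedge\beta)$. The terms in which $\iota_E$ removes some $dy_l$ are killed by $\Pi$. The remaining terms give the two contractions in $\delta$, since $\fh$ preserves $R$ and $\mu(R)\subset N^*$. This proves the claim.

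The second page of the spectral sequence of $K_0^L$ is therefore $H(B)^L$, and no differential leaves degree zero. So, for each $\nu$, the degree zero cohomology of $K_0^L$ has a finite filtration whose graded pieces are quotients of direct summands of $H^0(B)^L$. All maps are $A_w$-linear and preserve length. The lemma follows.
\end{proof}

\begin{lemma}\label{invariants}
The algebra $H^0(B)^L$ is generated by the images of $A_w$ and of $(\Sym\fh_0^*)^L$. In particular it is generated in length zero as an $A_w$-module.
\end{lemma}

\begin{proof}
By the table, $B^0=\C[R_0]\otimes\Sym\fh_0^*\otimes\Lambda\fh_1^*$. We describe its generators as the entries of generic matrices on $M=\bigoplus_kM_k$.

The space $R_0$ consists of the $\mathfrak{sl}_2$-invariants in $E$. Its generic point is a representation $x$ of $\overline Q$ on each $M_k$, together with maps $u:W\to M_1$ and $\bar u:M_1\to W$. The generic point $z$ of $\fh_0$ is a graded endomorphism of each $M_k$. The $\C[\phi]$-linear maps $J_k\to J_l$ of $\gamma$-weight one are the multiples of the inclusions $J_k\to J_{k+1}$, $1\mapsto\phi$, and of the projections $J_{k+1}\to J_k$. So the generic point $\psi$ of $\fh_1$ consists of graded maps
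\[
\psi^+:M_k\to M_{k+1},\qquad\psi^-:M_{k+1}\to M_k\qquad(k\geq1),
\]
whose entries are odd. We set $\psi^-=0$ on $M_1$.

The algebra $H^0(B)$ is the quotient of $B^0$ by the ideal generated by the images under $\delta$ of the generators of degree $-1$. Consequently the following relations hold in $H^0(B)$.
\begin{enumerate}
\item $[z,x]=0$ and $zu=0$. These come from the differentials of the linear functions on $R_0$.
\item $[\psi^\pm,x]=0$ and $\psi^\pm u=0$. These come from the linear functions on $R_1$.
\item $[\psi^\pm,z]=0$. These come from $\fh_1^*\subset\Sym\fh^*$.
\item $(\psi^\pm)^2=0$, and $\psi^+\psi^-+\psi^-\psi^+=0$ on $M_k$ for $k\geq2$. Indeed $\fh_2^*\subset\Lambda\fh_+^*$ gives $\psi^2=0$ on $V$. Two inclusions, or two projections, have nonzero composite. An inclusion and a projection compose in either order to $\phi$, which is nonzero on $J_k$ for $k\geq2$.
\item $\sum_\alpha[x_\alpha,x_{\bar\alpha}]+u\bar u=0$ on $M$. These come from $N_0$.
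\end{enumerate}
There are no Chevalley--Eilenberg terms in (1) and (5), because $\fh_+$ kills $R_0^*$ and $N_0$ by \eqref{signs}. Relation (5) says that $M_1\oplus W$ is an $\cR$-module and that the other $M_k$ are $\cp$-modules.

As $L$ is reductive, $H^0(B)^L$ is a quotient of the invariants in the tensor algebra on the generators of $B^0$. By the first fundamental theorem for general linear groups, applied as in \cite{LP}, it is generated by elements of two kinds: the entries of $\bar u\,\omega\,u$, and the traces $\tr_{M_k}(\omega)$. Here $\omega$ is a word in the arrows $x$, the vertex idempotents, $z$ and $\psi^\pm$, which starts and ends in the same $M_k$.

If $\omega$ contains $z$ or $\psi^\pm$, then $\omega u=0$ by (1) and (2). So the elements of the first kind lie in the image of $A_w$.

Next consider a trace in which some $\psi^\pm$ occurs. Then $\psi^+$ and $\psi^-$ occur equally often. By (2), (3) and a cyclic rotation, the trace equals $\pm\tr_{M_k}(P\Psi)$ for some $k$. Here $P$ is a word without $\psi^\pm$, and $\Psi$ is a word in $\psi^\pm$ whose rightmost letter is $\psi^+$. By (4),
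\[
\psi^+\psi^+=0,\qquad\psi^-\psi^-\psi^+=0,\qquad\psi^+\psi^-\psi^+=-\psi^-\psi^+\psi^+=0 .
\]
So we may assume that $\Psi=\psi^-\psi^+$. Put $t_k=\tr_{M_k}(P\psi^-\psi^+)$. Moving the odd matrix $\psi^+$ around the trace, and applying (4) on $M_{k+1}$, we find
\[
t_k=-\tr_{M_{k+1}}(P\psi^+\psi^-)=\tr_{M_{k+1}}(P\psi^-\psi^+)=t_{k+1}.
\]
Since $M_k=0$ for large $k$, all the $t_k$ vanish.

By (1), the remaining traces have the form $\tr_{M_k}(z^lx_p)$ for a closed path $p$ in $\overline Q$. If $p$ is trivial, this element lies in $(\Sym\fh_0^*)^L$. Otherwise Lemma \ref{cycles} writes $p$ as a linear combination of commutators and of multiples of the preprojective relations. Commutators contribute zero, because $z$ commutes with $x$. By (5), the other terms contribute zero for $k\geq2$, and for $k=1$ they contribute multiples of elements $\tr_W(\bar u\,z^lx_{p'}u)$. These are of the first kind.

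This proves the first assertion. The second follows because $\fh_0^*$ has length zero.
\end{proof}

There are finitely many nilpotent orbits in $\fg_v$, so the two lemmas give the following result.

\begin{proposition}\label{whole}
For all $v$ and $w$, including $w=0$, the group $\HH^n_{\nil}(X(v,w))$ vanishes for $n>0$, and $\HH^0_{\nil}(X(v,w))$ is generated in length zero over $A_w$.
\end{proposition}

\subsection{Restriction to the costable locus}
For $v=v'+v''$, let $S_{v'}\subset X$ be the set of points at which the subspace generated by the image of $u$ under $x$ and $\phi$ has dimension vector $v'$. By semicontinuity these sets are locally closed, and they can be ordered so that all initial unions are closed. The last one is $S_v=X^{\cs}$.

Fix a decomposition $V=V'\oplus V''$ with these dimension vectors, and let $P\subset G_v$ be the stabilizer of $V'$. Let $F\subset X$ be the set of points at which the generated subspace equals $V'$. It is open in a linear subspace of $X$. We have the convolution diagram
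\[
Z=X^{\cs}(v',w)\times X(v'',0)\ \xleftarrow{\ \kappa\ }\ F\ \longrightarrow\ X(v,w),
\]
in which $\kappa$ takes submodule and quotient; compare \cite[Section 4]{SS}. The map $\kappa$ is a vector bundle, and it is invariant under the unipotent radical of $P$. On the reduced variety $S_{v'}$, the generated subspace is the image of a map of vector bundles of constant rank. It therefore defines a morphism to $G_v/P$. Hence $S_{v'}=G_v\times_PF$, and this variety is smooth.

\begin{proposition}\label{hall}
There is an isomorphism, preserving degrees,
\[
\HH^\bullet_{S_{v'}\cap\,\nil}(X(v,w))\cong\HH^\bullet_{\nil}(X^{\cs}(v',w))\otimes\HH^\bullet_{\nil}(X(v'',0)).
\]
\end{proposition}

\begin{proof}
Let $\lambda:\C^*\to G_v$ act trivially on $V'$ and by scalars on $V''$. It is central in the Levi factor $G_{v'}\times G_{v''}$ of $P$, and it acts trivially on $Z$. Call a representation of $\lambda$ \emph{positive} if $\lambda(t)$ acts on it by positive powers of $t$.

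The fibres of $\kappa$ and the nilradical $\fp_+$ of $\fp$ consist of maps from $V''$ to $V'$ or to $W$. So their duals are positive. Let $N$ now denote the normal bundle of $S_{v'}$, and let $c$ be its rank. Along $F$, it is a quotient of a space of maps from $V'$ or $W$ to $V''$, and this space is positive.

Apply (H3), and filter $\Omega_X^\bullet|_{S_{v'}}$ by the powers of the ideal generated by $N^*$. The differential preserves this filtration, because the vector fields of $\fg_v$ are tangent to $S_{v'}$. By Lemma \ref{change}, the resulting quotients are computed, up to shift, by the $P$-equivariant complexes
\[
\Sym^aN\otimes\Lambda^bN\otimes\cc^\bullet(F,P),\qquad a\geq0,\quad0\le b\le c .
\]
The piece $a=b=0$ is a subcomplex, and it has no shift of degree: its factor $\det N\otimes\det N^*$ has $q=p=c$ and $r=0$ in \eqref{degree}.

To compute $P$-equivariant cohomology, we push forward along the affine map $\kappa$, form the Chevalley--Eilenberg complex of $\fp_+$, and take $(G_{v'}\times G_{v''})$-equivariant cohomology on $Z$. Only the $\lambda$-invariant part survives the last step. By the positivity statements above, this part is zero unless $a=b=0$. In that case it is $\cc^\bullet(Z,G_{v'}\times G_{v''})$.

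The nilpotent support condition amounts to tensoring with the \v Cech complex of the functions $\tr(\phi_i^l)$, for $i\in Q_0$ and $1\le l\le v_i$. These functions are pulled back from $Z$, so the argument is unaffected. On $Z$ they define the product of the two nilpotent loci, and $f$ restricts to the sum of the two potentials. Now apply (H2).
\end{proof}

\begin{theorem}\label{generation}
Let $Q$ be a Dynkin quiver. Then $H^q(\cm(v,w),\Omega^p)=0$ for $q>p$, and the $A_w$-module $\bigoplus_pH^p(\cm(v,w),\Omega^p)$ is generated in length zero.
\end{theorem}

\begin{proof}
We show by induction on $\sum_iv_i$ that $\HH^n_{\nil}(X^{\cs}(v,w))=0$ for $n>0$. By the induction hypothesis and Propositions \ref{whole} and \ref{hall}, the cohomology with support in $S_{v'}\cap\nil$ vanishes in positive degrees whenever $v'\neq v$. By (H1), the same holds for the union of these sets, which is the nilpotent part of $X\setminus X^{\cs}$. A second application of (H1) shows that the restriction map
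\[
\HH^n_{\nil}(X)\to\HH^n_{\nil}(X^{\cs})
\]
is surjective for all $n\geq0$. Proposition \ref{whole} now completes the induction. It also shows that $\HH^0_{\nil}(X^{\cs})$ is generated in length zero. The theorem follows from Proposition \ref{reduction}.
\end{proof}

The vanishing statement is known for all symplectic resolutions, see \cite{Kaledin}. It is the generation statement that we need below.

\section{Normality of the isospectral commuting variety}\label{isospectral}

Let $G$, $\fg$ and $\ft$ be as in the introduction, and write $\fX=\fX_\fg$. We denote its points by $(\xi,\eta,s,t)$. The variety $\fX$ is irreducible of dimension $\dim\fg+\dim\ft$, and it is finite over the commuting variety. The group $\GL_2$ acts on it by linear substitutions in $(\xi,\eta)$ and in $(s,t)$. The diagonal torus gives a bigrading, in which the coordinates of $\xi$ and $s$ have bidegree $(1,0)$ and those of $\eta$ and $t$ have bidegree $(0,1)$. Let $O=\C[\fX]$ and let $\widetilde O$ be its normalization.

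\subsection{Ginzburg's description of the normalization}
Let $\cb$ be the variety of Borel subalgebras $\fb\subset\fg$. We write $\fn=[\fb,\fb]$ and identify $\fb/\fn$ with $\ft$. The same letters denote the corresponding vector bundles on $\cb$ and their pullbacks. The smooth variety
\[
Y=\{(\fb,\xi,\eta):\xi,\eta\in\fb\}
\]
maps to $\fg\times\fg\times\ft\times\ft$ by $(\xi,\eta,\xi\bmod\fn,\eta\bmod\fn)$. Let $\ck$ be the Koszul complex on $Y$ of the section $[\xi,\eta]$ of $\fn$. Its generators $\fn^*$ are placed in cohomological degree $-1$ and have bidegree $(1,1)$.

\begin{theorem}[{\cite[Theorems 1.3.4 and 1.6.1]{Ginzburg12}}]\label{ginzburg}
The ring $\widetilde O$ is Gorenstein. The hypercohomology $H^m(Y,\ck)$ vanishes for $m\neq0$, and $H^0(Y,\ck)\cong\widetilde O$ as bigraded algebras over $\C[\fg\times\fg\times\ft\times\ft]$.
\end{theorem}

We also need the following known facts, see \cite[Section 2]{Ginzburg12}. Let $\widetilde\fg=\{(\fb,\xi):\xi\in\fb\}$. Recall that $\fg\times_{\fg/\!/G}\ft$ is normal, and that the map from $\widetilde\fg$ to it is proper and is an isomorphism over the regular elements.

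\begin{lemma}\label{regular}
Let $\fX^{\reg}\subset\fX$ be the open set where $\xi$ is regular. The map $s:\fX^{\reg}\to\ft$ is smooth with irreducible fibres. The locus where neither $\xi$ nor $\eta$ is regular has codimension at least two. In particular $\fX$ is smooth in codimension one.
\end{lemma}

\begin{proof}
If $\xi\in\fb$ is regular, then its centralizer lies in $\fb$. So the bundle of centralizers over the regular part of $\widetilde\fg$ embeds as a closed subvariety of $\fg^{\reg}\times\fg\times\ft\times\ft$. It is irreducible, and it agrees with $\fX$ where $\xi$ is regular semisimple. Hence it equals $\fX^{\reg}$. The map $\widetilde\fg\to\ft$ is smooth with irreducible fibres, which gives the first assertion.

Consider a decomposition class in $\fg$ whose Levi subalgebra has a centre of dimension $d$. The commuting pairs with $\xi$ in this class form an irreducible set of dimension $\dim\fg+d$. If $\xi$ is not regular and $d\geq\dim\ft-1$, then $\xi$ is semisimple and $d=\dim\ft-1$. In that case a general element $\eta$ of its centralizer is regular. This gives the second assertion.
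\end{proof}

\subsection{The proof of the main theorem}
We identify $T^*\cb$ with $\{(\fb,\xi):\xi\in\fn\}$. The Springer map makes
\[
\mathsf H_\fg=\bigoplus_pH^p(T^*\cb,\Omega^p)
\]
a $\C[\fg]$-module. It is graded by the weight for the dilation of the fibres. Its part of weight zero is the pullback of $\bigoplus_pH^p(\cb,\Omega^p)$.

\begin{proposition}\label{bridge}
The variety $\fX_\fg$ is normal if and only if the $\C[\fg]$-module $\mathsf H_\fg$ is generated in weight zero.
\end{proposition}

\begin{proof}
Let $I\subset O$ be the ideal generated by the coordinates of $\eta$ and $s$. Tensor $\ck$ with the Koszul complex on these coordinates. By Theorem \ref{ginzburg}, the zeroth hypercohomology of the product is $\widetilde O/I\widetilde O$. We compute it in a second way.

The map $s:Y\to\ft$ is smooth, and its zero fibre $Y_0$ is the total space of the bundle $\fb$ over $T^*\cb$. So the product is quasi-isomorphic to the Koszul complex on $Y_0$ of the section $(\eta,[\xi,\eta])$ of $\fg\oplus\fn$. This section is linear in $\eta$. It is the first map in the standard exact sequence of bundles on $T^*\cb$,
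\[
0\to\fb\to\fg\oplus\fn\to\mathcal T_{T^*\cb}\to0 ,
\]
which presents the tangent bundle of a homogeneous vector bundle. Push the Koszul complex forward to $T^*\cb$. Its part of second degree $p$ is
\[
\Lambda^p(\fg\oplus\fn)^*\to\Lambda^{p-1}(\fg\oplus\fn)^*\otimes\fb^*\to\dots\to\Sym^p\fb^*,
\]
placed in cohomological degrees $-p,\dots,0$. It is quasi-isomorphic to $\Omega^p[p]$. Therefore
\begin{equation}\label{fibre}
\widetilde O/I\widetilde O\cong\mathsf H_\fg .
\end{equation}
This isomorphism is linear over the functions of $\xi$, and it matches the first degree with the weight.

Next, the part of $\widetilde O$ of first degree zero is $H^0(\widetilde\fg,\co)=\C[\fg\times_{\fg/\!/G}\ft]$, again by Theorem \ref{ginzburg}. It is generated by the coordinates of $\eta$ and $t$, so it lies in $O$.

Suppose that $\mathsf H_\fg$ is generated in weight zero. Then \eqref{fibre} gives $\widetilde O=O+I\widetilde O$, and the graded Nakayama lemma gives $\widetilde O=O$. Conversely, suppose that $\widetilde O=O$. Then $\widetilde O/I\widetilde O$ is generated over the functions of $\xi$ by the monomials in $t$, and these have first degree zero.
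\end{proof}

\begin{lemma}\label{springer}
Suppose that $\mathsf H_\fg$ is generated in weight zero. Then, for every nilpotent $e\in\fg$, the classes of the irreducible components of the Springer fibre $\cb_e$ are linearly independent in $H_*(\cb,\C)$.
\end{lemma}

\begin{proof}
The variety $\cb_e$ is equidimensional, say of dimension $d$. Let $C_1,\dots,C_l$ be resolutions of its components, and let $\pi:C=\bigsqcup C_k\to T^*\cb$ be the natural map into the fibre over $e$. We claim that
\[
\pi^*:H^d(T^*\cb,\Omega^d)\to H^d(C,\Omega^d_C)=\C^l
\]
is surjective.

Let $\mathcal F$ be the image of $\Omega^d\to\pi_*\Omega^d_C$. The $(d+1)$-st direct image of any coherent sheaf under the Springer map vanishes near $e$, and $\mathcal F$ is supported over $e$. So $H^d(T^*\cb,\Omega^d)$ maps onto $H^d(\mathcal F)$. The support of $\pi_*\Omega_C^d/\mathcal F$ has dimension less than $d$, so $H^d(\mathcal F)$ maps onto $H^d(\pi_*\Omega^d_C)$. The last group equals $H^d(C,\Omega^d_C)$ by Grauert--Riemenschneider vanishing. This proves the claim.

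The ring $\C[\fg]$ acts on the target of $\pi^*$ through evaluation at $e$. By the hypothesis, $H^d(\cb,\Omega^d)$ therefore maps onto $\C^l$. This map is given by integration over the components, so their classes are independent.
\end{proof}

\begin{theorem}\label{main}
For a complex reductive Lie algebra $\fg$ the following are equivalent:
\begin{enumerate}
\item all simple factors of $\fg$ are of type $A$;
\item $\fX_\fg$ is normal;
\item $\fX_\fg$ is Gorenstein;
\item $\fX_\fg$ is Cohen--Macaulay.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{ginzburg} shows that (2) implies (3), and (3) implies (4). By Lemma \ref{regular} and Serre's criterion, (4) implies (2).

By Theorem \ref{generation} and Example \ref{flag}, the module $\mathsf H_{\gl_n}$ is generated in weight zero. So $\fX_{\gl_n}$ is normal by Proposition \ref{bridge}. The construction $\fg\mapsto\fX_\fg$ commutes with products, and it sends an abelian Lie algebra to an affine space. Hence (1) implies (2).

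Finally assume (2). The connected group $G$ acts trivially on $H_*(\cb,\C)$. By Proposition \ref{bridge} and Lemma \ref{springer}, the centralizer of any nilpotent $e$ must then preserve each component of $\cb_e$. Thus only trivial local systems occur in the Springer correspondence for $\fg$. But a nontrivial local system occurs for every simple Lie algebra which is not of type $A$, see \cite[Section 13.3]{Carter}. This gives (1).
\end{proof}

\subsection{Quot schemes and covariants}
Let $\operatorname{Quot}_{r,n}$ be the scheme of quotients of $\co_{\C^2}^{\oplus r}$ of length $n$.

\begin{corollary}\label{quot}
For all $r,n\geq1$, the reduced fibre product of $\operatorname{Quot}_{r,n}$ and $(\C^2)^n$ over $\Sym^n\C^2$ is normal and Gorenstein.
\end{corollary}

\begin{proof}
Choosing a basis of the quotient gives a principal $\GL_n$-bundle over this variety. Its total space is the open subset of $\fX_{\gl_n}\times\Hom(\C^r,\C^n)$ on which the image of $\C^r$ generates $\C^n$ under $\xi$ and $\eta$. Both properties descend along smooth surjections.
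\end{proof}

For $r=1$ this is the main theorem of \cite{Haiman01}.

\begin{corollary}\label{covariants}
Let $U$ be a finite-dimensional rational $\GL_n$-module and let $F\in\C[\ft\times\ft]\otimes U_0$. Then $F$ is a $\C[\ft\times\ft]$-linear combination of restrictions of equivariant polynomial maps $\gl_n\times\gl_n\to U$ if and only if
\[
e_{ij}^kF\in(s_i-s_j,\,t_i-t_j)^k\otimes U\qquad\text{for all }i\neq j\text{ and }k\geq1 .
\]
\end{corollary}

\begin{proof}
Let $G=\GL_n$, with diagonal torus $T$. Since $G$ is reductive, the linear combinations in question are exactly the restrictions to $\{(s,t,s,t)\}$ of the equivariant regular maps $\fX\to U$.

Let $\fX^\circ\subset\fX$ be the open set on which the $n$ points $(s_i,t_i)$ are distinct. It is the product of $G/T$ with an open subset of $\ft\times\ft$. So $F$ defines an equivariant map $\widetilde F:\fX^\circ\to U$. By Theorem \ref{main}, this map extends to $\fX$ if and only if it has no pole along the divisorial components of $\fX\setminus\fX^\circ$. These components are stable under $\GL_2$, so they meet $\fX^{\reg}$ by Lemma \ref{regular}. By the same lemma, they are among the closures of the irreducible divisors $\Delta_{ij}=\{s_i=s_j\}\subset\fX^{\reg}$.

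Consider the smooth variety of quadruples $(g,s,t,c)\in G\times\ft\times\ft\times\C$ with $t_i-t_j=c(s_i-s_j)$. It maps dominantly to $\fX$ by
\[
(g,s,t,c)\mapsto\bigl(g\cdot(s+e_{ij}),\ g\cdot(t+ce_{ij}),\ s,\ t\bigr).
\]
Its divisor $s_i=s_j$ dominates $\Delta_{ij}$, because for general $s$ on this hyperplane the centralizer of $s+e_{ij}$ consists of the elements $t+ce_{ij}$ with $t_i=t_j$. So $\widetilde F$ is regular along $\Delta_{ij}$ if and only if its pullback is regular along $s_i=s_j$. This pullback is
\[
g\,\exp\Bigl(-\frac{e_{ij}}{s_i-s_j}\Bigr)F(s,t).
\]
The terms $e_{ij}^kF$ take values in distinct weight spaces. Hence the pullback is regular if and only if each $e_{ij}^kF$ becomes divisible by $(s_i-s_j)^k$ after the substitution $t_i-t_j=c(s_i-s_j)$. This is the stated condition.
\end{proof}

\end{document}
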